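# Primitive disk complexes for lens spaces in every genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cho and Koda proved that the primitive disk complex for the genus two Heegaard splitting of $L(p,q)$, $1\le q\le p/2$, is contractible if $p\equiv\pm1\pmod q$ and disconnected otherwise. We decide connectivity and contractibility in all higher genera. In genus three the complex is connected for every lens space, and its first homology has infinite rank. In genus at least four it has infinitely many components. We deduce that the genus three Goeritz group of every lens space is finitely generated.

## 1. Introduction

A Heegaard splitting $(V,W;\Sigma)$ cuts a closed orientable $3$-manifold into two handlebodies along a surface $\Sigma$. An essential disk in one handlebody is *primitive* if its boundary crosses that of some disk in the other, a *dual disk*, exactly once. The *primitive disk complex* $\mathcal P(V)$ has a vertex for each isotopy class of primitive disks in $V$, and a simplex for each collection with disjoint representatives. It carries an action of the *Goeritz group*, the group of isotopy classes of orientation-preserving homeomorphisms of the manifold that preserve $V$.

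In genus two these complexes are well understood. Cho [C] proved contractibility for $S^3$. For $L(p,q)$ with $1\le q\le p/2$, Cho and Koda [CK1] proved that $\mathcal P(V)$ is contractible if $p\equiv\pm1\pmod q$ and has infinitely many components otherwise. They later gave finite presentations of the genus two Goeritz groups of all lens spaces [CK2].

The disk surgery behind these results fails in higher genus, already for $S^3$ [CKL]. In genus three, the Goeritz group is known to be finitely generated for $S^3$ [FS] and for connected sums of two lens spaces [CZ]. For $S^3$, a quotient of $\mathcal P(V)$ is known to be connected in every genus [CL].

In this paper we extend the classification of Cho and Koda to all genera. The main results are Theorems 6.1 and 6.3: **in genus three, $\mathcal P(V)$ is connected for every lens space, and $H_1(\mathcal P(V))$ has infinite rank.** Finite generation of the Goeritz group follows (Corollary 6.2). Theorem 6.4 shows that $\mathcal P(V)$ has infinitely many components in genus at least four. Thus the contractible complexes found in [CK1] are the only ones in any genus (Theorem 6.5).

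Our proof of connectivity compares a family of Heegaard surfaces with the sweepout by tori. It builds on Rubinstein–Scharlemann [RS] and Bachman [B], and on the use of weak reducing pairs in [FS]. A related count of saddles for $S^3$ appears in [I]. The negative results use the eyeglass twists of [FS] and the trees of Kent, Leininger and Schleimer [KLS].

We point out one conflict with the literature. The proof of Theorem 6.4 applies equally to $S^3$, where its conclusion is incompatible with the Powell conjecture in genus at least four, asserted in the preprint [I]. No result of [I] is used here.

Throughout, $L=L(p,q)$ with $p\ge2$, and $(V,W;\Sigma)$ is a genus $g$ splitting of $L$. It is a stabilization of the genus one splitting, whose surface is unique up to isotopy [BO]. Disks in a handlebody are essential unless stated otherwise, and we often identify a disk with its boundary. For a non-separating disk $b$ in a handlebody $U$, we write $U_b$ for $U$ cut along $b$, and call the two copies of $b$ in $\partial U_b$ its *scars*. Since $H_1(L)$ is finite, no nonzero class of $H_1(\Sigma)$ vanishes in both $H_1(V)$ and $H_1(W)$.

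## 2. Primitive disks in a handlebody

We begin with two standard observations.

**Lemma 2.1.** *Let a simple closed curve $y$ meet a non-separating curve $b$ minimally on a compact orientable surface, and let $S$ be the result of compressing along $b$. An arc of $y-b$ with both ends on one scar closes up through that scar to a curve which bounds no disk in $S$.*

*Proof.* Otherwise the arc and an arc on the boundary of the scar bound a disk. By minimality this disk contains the second scar, and every arc leaving the second scar ends on the first. The first scar then carries more endpoints than the second, which is impossible. ∎

In particular, let $b$ and $y$ be distinct non-separating disks in $U$. Then $y$ itself, or an outermost subdisk of $y$ cut off by $b$, is essential in $U_b$.

**Lemma 2.2.** *Let $y$ be a curve on the boundary of a handlebody, and suppose that the set $\mathcal D$ of disks crossing $y$ once is non-empty. Every disk missing $y$ is disjoint from a member of $\mathcal D$. Any two members of $\mathcal D$ are joined by a sequence in $\mathcal D$ with consecutive terms disjoint.*

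*Proof.* Let $D\in\mathcal D$ intersect a disk $x$ which meets $y$ at most once. Some outermost subdisk of $x$ cut off by $D$ misses $y$. One of the two disks from surgery on $D$ along it belongs to $\mathcal D$, is disjoint from $D$, and meets $x$ in fewer arcs. Now use induction. ∎

Let $\mathcal G$ be the bipartite graph whose vertices are the primitive disks in $V$ and in $W$, where disks on opposite sides are adjacent if they meet at most once. Two primitive disks are *equivalent* if they lie in one component of $\mathcal G$. By Lemma 2.2, equivalent disks in $V$ lie in one component of $\mathcal P(V)$.

For the genus two splitting of $S^3$ all primitive disks are equivalent. Indeed, $\mathcal P(V)$ is connected [C], and each of two disjoint non-isotopic primitive disks has a dual disk missing the other [G, C].

## 3. Weak reducing pairs in genus three

In this section and the next, $g=3$. A *weak reducing pair* consists of disjoint disks $a\subset V$ and $b\subset W$. If both are non-separating we call them *neighbors*, and then $\Sigma-(a\cup b)$ is connected. A non-separating disk is *flexible* if it has at least two neighbors. Primitive disks are flexible, and we call the other flexible disks *semiprimitive*. All statements below are symmetric in $V$ and $W$.

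**Lemma 3.1.** *Let $a\subset V$ and $b\subset W$ be neighbors.*

1. *If $b$ is flexible, then $\partial b$ is a power of a primitive element of $\pi_1(V_a)$. If $b$ is semiprimitive, it lies in the first summand of a decomposition into a genus one splitting of $L$ and a genus two splitting of $S^3$.*
2. *At least one of $a,b$ is flexible, and at most one is semiprimitive.*

*Proof.* By Lemma 2.1, a second neighbor of $b$ yields a disk in $V_a$ missing $b$. Given such a disk we can find a non-separating one, which is a second neighbor. So $b$ is flexible exactly when $\partial V_a-\partial b$ is compressible in $V_a$.

In that case $\partial b$ lies on a solid torus summand of $V_a$, with winding number $k\ge1$, and $b$ is primitive exactly when $k=1$. If $k\ge2$, this summand and a neighborhood $N(b)$ form a punctured lens space. Its complement is a ball because $L$ is prime. This proves (1).

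The manifold $L$ is the union of $V_a\cup N(b)$ and $W_b\cup N(a)$ along a torus. Jaco's lemma [J] says that attaching a $2$-handle to a genus two handlebody, along a curve with incompressible complement, gives a manifold with incompressible boundary. If neither disk were flexible, $L$ would therefore contain an incompressible torus. If both were semiprimitive, $L$ would contain two disjoint punctured lens spaces. ∎

Let $b\subset W$ be semiprimitive, and write $V=J\natural H_0$, where $J$ is the solid torus of the genus one summand. Replace $J$ by a solid torus with the same boundary in which $\partial b$ is a longitude, obtaining $V^*$. A curve in $\Sigma-b$ bounds a disk in $V$ if and only if it does in $V^*$, since $\pi_1(\partial J-b)*\pi_1(H_0)$ injects into both fundamental groups.

Attaching a $2$-handle to $V^*$ along $\partial b$ gives a genus two handlebody $H$, and $(H,W_b)$ is a splitting of $S^3$. The cocore $\tau$ of the handle is a trivial arc in $H$. Thus *the disks of $V$ missing $b$ are the disks of $H-\tau$*. Disks of $V^*$ crossing $b$ once correspond to *bridge disks*, that is, disks of parallelism between $\tau$ and $\partial H$.

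**Lemma 3.2.** *If $b\subset W$ is semiprimitive, then primitive disks of $V$ missing $b$ exist and are all equivalent.*

*Proof.* By Lemma 2.2, these are exactly the disks of $H-\tau$ which are primitive for $(H,W_b)$, and each of them misses a bridge disk.

Fix a bridge disk $\Delta$, and shrink $\Delta\cap\partial H$ to a point. A path in the graph $\mathcal G$ of $(H,W_b)$ can be drawn away from this point, and it then gives a path in the graph of $(V,W)$. Moving a primitive disk across the point does not change its equivalence class, since it keeps a dual disk. So the primitive disks missing $\Delta$ lie in one class $[\Delta]$.

By Lemma 2.2 it remains to show that $[\Delta]=[\Delta']$ when $\Delta\cap\Delta'=\tau$. We use induction on the least number of arcs in which a primitive disk $x$ of $(H,W_b)$ meets the disk $\Delta\cup\Delta'$. If this number is zero, $x$ belongs to both classes.

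Otherwise let $\Delta''$ be an outermost subdisk of $x$. After moving $x$ by an isotopy preserving $\Delta\cup\Delta'$, the arc cutting off $\Delta''$ is $\tau$. Then $\Delta''$ is a bridge disk, and each of $\Delta\cup\Delta''$ and $\Delta'\cup\Delta''$ meets $x$ in fewer arcs up to isotopy. Hence $[\Delta]=[\Delta'']=[\Delta']$. ∎

For a separating disk $x$, let $\hat x$ be the meridian of the solid torus it cuts off. For non-separating $x$, put $\hat x=x$.

**Lemma 3.3.** *To each disk $x$ in a weak reducing pair one can assign an equivalence class $\Phi(x)$ of primitive disks with the following properties.*

1. *$\Phi(x)=\Phi(\hat x)$, and $\Phi(x)$ is the class of $x$ if $x$ is primitive.*
2. *$\Phi(a)=\Phi(b)$ whenever $a\subset V$ and $b\subset W$ meet at most once.*

*Proof.* For semiprimitive $x$, take the class given by Lemma 3.2. If $x$ has exactly one neighbor, that neighbor is flexible, and we take its value. Together with (1) this defines $\Phi$ on non-separating disks having a neighbor. Property (2) holds for dual pairs, and for neighbors by Lemma 3.1(2).

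Now let $(a,b)$ be any weak reducing pair. Either $\hat a,\hat b$ are neighbors, or they are the two meridians of a genus one summand. In the second case they are dual, or both are semiprimitive and miss a dual pair in the other summand. In every case $\Phi(\hat a)$ and $\Phi(\hat b)$ are defined and equal. ∎

## 4. Level curves on a Heegaard surface

Fix $f\colon L\to[0,1]$ whose levels over $(0,1)$ are Heegaard tori and whose extreme levels are the two core circles. Let $e_z\colon\Sigma\to L$ be a family of embeddings isotopic to the inclusion, parametrized by a square, and put $h_z=f\circ e_z$. By multijet transversality, a small perturbation makes the family *generic* in the following sense.

- Each $e_z(\Sigma)$ meets the cores in finitely many points.
- Away from the cores, the critical points of $h_z$ have type $A_1$, $A_2$ or $A_3$. If $\mu_t$ is the sum of their Milnor numbers on the critical level $t$, then
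$$\sum_t(\mu_t-1)\le2.\tag{4.1}$$
- Where two levels each contain two critical points, the two differences of critical values are local coordinates on the square.

A disk in $V$ or $W$ is *visible* at $z$ if its boundary is isotopic to a regular level curve of $h_z$. Visibility is an open condition, and the disks visible at $z$ are pairwise disjoint. We call $z$ *bad* if no disk is visible.

We use two elementary facts.

**(A)** If a regular level curve is essential in $\Sigma$ but not in its level torus, then some curve on that level bounds a visible disk. To see this, take one that is innermost in the torus, and remove the inessential intersections from its disk by disk exchanges.

**(B)** The three boundary curves of a pair of pants between two levels are not all essential in their tori. Indeed, two essential curves on one torus are parallel, so the third curve has even homology class.

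**Lemma 4.1.** *If $z$ is bad, then $\Sigma$ is the union of annuli and two subsurfaces $Q_1,Q_2$ with the following properties. The $Q_i$ are components of the preimages of two disjoint intervals. Each has exactly two critical points, which are non-degenerate saddles on one level. The curves of $\partial Q_i$ are essential both in $\Sigma$ and in their tori. Finally, $e_z|_{Q_1\cup Q_2}$ extends to a map from $\Sigma$ to the complement of the cores.*

*Proof.* Choose regular values $t_0<\dots<t_n$ with at most one critical value between consecutive ones, such that each of $h_z^{-1}[0,t_0]$ and $h_z^{-1}[t_n,1]$ lies in a disk of $\Sigma$. Remove the maximal disks of $\Sigma$ bounded by curves on these levels, obtaining $\Sigma^\circ$. The remaining curves are essential in their tori by (A). They cut $\Sigma^\circ$ into pieces $Q$, each a component of some $h_z^{-1}[t_{j-1},t_j]$.

No piece is a disk, so no piece contains an extremum. Hence $\chi(Q)=-k_Q$, where $k_Q$ counts topological saddles. Let $\bar Q$ be $Q$ with its removed disks restored. Then $-k_Q\le\chi(\bar Q)\le0$ and $\sum\chi(\bar Q)=-4$. By (B), $\chi(\bar Q)<0$ forces $k_Q\ge2$. Summing over these pieces and using (4.1), we get
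$$2\ge\sum(k_Q-1)\ge\tfrac12\sum k_Q\ge2 .$$
So there are exactly two such pieces, and each has $k_Q=2$ and $\bar Q=Q$. Their saddles are non-degenerate and lie on two different levels, and every other critical level has just one critical point.

Any other piece which meets a removed disk is thus a pair of pants with two essential boundary curves. By (B), its third curve is inessential in its torus. This gives the required extension. ∎

Let $\rho\colon H_1(\Sigma)\to\mathbb Z^2$ be induced by this extension. It is nonzero on each curve of $\partial Q_i$.

When $z$ is perturbed so that the saddles of $Q_i$ have different heights, the levels between them cut $Q_i$ into two pairs of pants. By (B) and (A), one of the cutting curves is inessential in its torus and bounds a visible disk. In particular, *bad points are isolated*. The two orders of the saddles give two such curves $\delta,\delta'\subset Q_i$, both killed by $\rho$.

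**Lemma 4.2.** *The curves $\delta,\delta'$ bound disks on opposite sides, say $D_i\subset V$ and $E_i\subset W$, and one of the following holds.*

- (a) *$D_i$ and $E_i$ are dual.*
- (b) *$Q_i$ is a four-holed sphere in which $D_i$ and $E_i$ have intersection number two.*
- (c) *$Q_i$ is a four-holed sphere, two of whose boundary curves cobound an annulus in $\Sigma$. Both $D_i$ and $E_i$ separate these two curves from the other two. Either $D_i,\hat E_i$ or $\hat D_i,E_i$ have intersection number two.*

*Proof.* The surface $Q_i$ is a neighborhood of its lower boundary together with two disjoint descending arcs $\beta,\beta'$. If there is one lower curve and the ends of the arcs are linked on it, then $\delta,\delta'$ cross once, which is (a). Otherwise $Q_i$ is a four-holed sphere. Reversing $f$ if necessary, it has two or three lower curves.

Suppose that there are three, or that there are two and one arc has both ends on the same curve. Then $\delta$ and $\delta'$ are the frontiers of neighborhoods of $c_1\cup\alpha\cup c_2$ and $c_2\cup\alpha'\cup c_3$, for three boundary curves $c_j$ and disjoint arcs $\alpha,\alpha'$. They cross twice. If their disks were on the same side, surgery would give a disk bounded by a curve of $\partial Q_i$, although $z$ is bad. This gives (b).

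There remains the case that both arcs join the two lower curves $c_1,c_2$. This case is preserved by reversing $f$, so assume that the other piece lies above $Q_i$. View $\beta,\beta'$ as bands in the lower level torus $T$. They lie in different components of $T-(c_1\cup c_2)$, since the upper curves are essential. Cutting these two annuli along the bands gives disks bounded by $\delta,\delta'$, which start on opposite sides of $\Sigma$. All other curves of $\Sigma\cap T$ lie in these disks. They are inessential in $\Sigma$ by (A), and we remove them by an isotopy fixing $Q_1\cup Q_2$.

Now $\Sigma$ meets the solid torus below $T$ in an annulus bounded by $c_1\cup c_2$. The annulus is incompressible because $z$ is bad, so it is boundary parallel. Its two sides in that solid torus are isotopic to the solid tori cut off by $D_i$ and $E_i$. So the meridian of one of these, say the one cut off by $\delta'$, crosses the annulus once. It meets $Q_i$ in a copy of $\beta'$, which crosses $\delta$ essentially in two points. This gives (c). ∎

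**Lemma 4.3.** *The four disks $D_1,E_1,D_2,E_2$ have the same value of $\Phi$.*

*Proof.* We know that $\Phi(D_1)=\Phi(E_2)$ and $\Phi(D_2)=\Phi(E_1)$, so one further equality suffices. Case (a) provides one. Assume therefore that both $Q_i$ are four-holed spheres. They are joined by four annuli or by two.

*Case 1: four annuli.* Both pieces satisfy (b), and all four disks are non-separating. By Lemma 3.1 and symmetry, we may assume that $\partial E_2$ is a power of a primitive element of $\pi_1(V_{D_1})$. The disk $D_2$ cuts $V_{D_1}$ into one or two solid tori. Each of the two arcs of $\partial E_2-D_2$ returns to its initial scar and closes up to a curve parallel to a component of $\partial Q_2$. Such a curve has nonzero winding number because $z$ is bad. So $\partial E_2$ is represented by
$$u^ntu^{\pm n}t^{-1}\quad\text{or}\quad u_1^{n_1}u_2^{n_2},\qquad n,n_1,n_2\ge1,$$
according as there are one or two solid tori.

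A cyclically reduced power of a primitive element of a rank two free group contains no letter together with its inverse, and does not contain the squares of both generators [OZ]. Hence there are two solid tori and, say, $n_1=1$. A meridian of the first crosses one pair of pants of each $Q_i-D_i$ in a single arc. It is therefore dual to both $E_1$ and $E_2$, and $\Phi(E_1)=\Phi(E_2)$.

*Case 2: two annuli.* Their cores $\ell,\ell'$ cut $\Sigma$ into two-holed tori $S_i\supset Q_i$. Let $\ell_i$ be the core of the annulus joining $Q_i$ to itself, and put $a_i=\hat D_i$ and $b_i=\hat E_i$.

If $Q_i$ satisfies (b), then one of $D_i,E_i$ is separating. Otherwise their classes would be $\ell+\ell_i$ and $\ell-\ell_i$ up to sign, forcing $\rho(\ell)=0$. Hence, in both (b) and (c), $S_i$ has the following *type $V$*, or the symmetric *type $W$*:

> A disk in $V$ cuts off a one-holed torus $T_i\subset S_i$ containing $\partial a_i$, and $\partial b_i$ consists of an essential arc in $T_i$ and an essential arc in the pair of pants $S_i-T_i$.

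In type $V$, let $k_i$ be the intersection number of $\partial a_i$ with the first arc. Define $k_i$ symmetrically in type $W$. If some $k_i\le1$, then $\Phi(a_i)=\Phi(b_i)$ and we are done. So assume that $k_1,k_2\ge2$.

Let $N_i$ be $S_i\times I$ with $2$-handles attached along $a_i$ and $b_i$. In type $V$, an arc from $\ell$ to $\ell'$ in $S_i-T_i$ crosses $b_i$ once, so the handle along $b_i$ cancels a $1$-handle. What remains is $T_i\times I$ with the handle along $a_i$. Thus $N_i$ is a solid torus. In it, $\ell$ is homotopic to the curve of $T_i$ missing $b_i$, and so has winding number $k_i$. The same holds in type $W$.

The rest of $L$ consists of the solid tori $R=V-N(a_1\cup a_2)$ and $R'=W-N(b_1\cup b_2)$, in which $\ell$ has winding numbers $n,n'\ge1$. The four solid tori meet in annuli parallel to $\ell$, so they give a Seifert fibration of $L$ with multiplicities $k_1,k_2,n,n'$. A Seifert fibration of a lens space has at most two exceptional fibers. Hence $n=n'=1$.

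If both $S_i$ have type $V$, a meridian of $R$ is dual to both $b_1$ and $b_2$, and we are done. Two surfaces of type $W$ are handled symmetrically.

Suppose finally that $S_1$ has type $V$ and $S_2$ has type $W$. Let $M$ be the two-holed torus between $T_1$ and $T_2$. Remove from $V$ the solid torus cut off by $\partial T_1$. The disk $a_2$ crosses $\partial T_2$ twice and cuts the remaining handlebody into a copy of $R$. As $n=1$, this handlebody is a product, with one end $T_2$ and the other end $M$ capped along $\partial T_1$. So every non-separating arc of $M$ with both ends on $\partial T_2$ extends through $T_2$ to the boundary of a disk in $V$. Likewise, such arcs with both ends on $\partial T_1$ extend through $T_1$ to boundaries of disks in $W$.

Identify the interior of $M$ with a flat torus minus two points lying on no common closed geodesic, so that $a_2\cap M$ is straight. For each rational slope $s$, the geodesics through the two points give disks $X_s\subset V$ and $Y_s\subset W$. The disks $X_s$ and $Y_t$ are disjoint if $s=t$, and dual if $s,t$ are adjacent in the Farey graph. That graph is connected, so all these disks are primitive and equivalent.

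Some $Y_s$ misses $a_2$. Some $Y_s$ also misses $a_1$, because the arcs $Y_s\cap T_1$ realize every slope in $T_1$. Hence $\Phi(a_1)=\Phi(a_2)$. ∎

Let $O_V$ and $O_W$ be the open sets of parameters at which a disk in $V$, respectively $W$, is visible. At $z\in O_V\cap O_W$ all visible disks have the same value $\Phi(z)$, and this function of $z$ is locally constant.

**Lemma 4.4.** *Every bad point has a neighborhood $O$ such that $\Phi$ is constant on $O\cap O_V\cap O_W$.*

*Proof.* At every other nearby point the saddles of some $Q_i$ have different heights, so $D_i$ or $E_i$ is visible. Apply Lemma 4.3. ∎

## 5. Systems of disks missing a fixed disk

We now prepare for the negative results, and allow any $g\ge3$. Write $t_k$ for the Dehn twist about $k$. Distances between curves are measured in the curve graph.

**Lemma 5.1.** *Let $U$ be a handlebody of genus at least two. Let $c,c'\subset\partial U$ be disjoint curves with connected complement, where $c$ crosses some disk of $U$ once. Let $\Lambda$ be the group generated by the twists about $c$ and about boundaries of one-holed tori containing $c$ or $c'$.*

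1. *For some $\lambda\in\Lambda$, every disk of $U$ crosses $\lambda(c)$ in both directions.*
2. *There are $\lambda\in\Lambda$, a hyperbolic metric on $\partial U$, and $N>0$ such that the following holds. If a simple closed geodesic is within distance $5$ of a disk of $U$, then each of its segments of length $N$ crosses the geodesic $\lambda(c)$.*

*Proof.* Write $U$ as the boundary sum of a handlebody $U_0$ and a solid torus with longitude $c$. Choose a simple curve on $\partial U_0$ representing $w=x_1^2\cdots x_m^2$, where the $x_j$ form a basis of $\pi_1(U_0)$. This element lies in no proper free factor. Band the curve to the meridian of the solid torus. The result and $c$ span a one-holed torus whose boundary $k$ represents $[c,w]$.

A free factor of $\pi_1(U)$ meets each subgroup in a free factor. So a free factor containing $[c,w]$ contains $\langle c,w\rangle$, and hence also $\pi_1(U_0)$. Therefore $k$ meets every disk of $U$.

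By [MS, Theorem 10.1], the disks then have projections of bounded diameter to the annulus about $k$. Fix a hyperbolic metric. The geodesic disk boundaries $e$ cross $k$ at angles bounded away from zero. The geodesics $t_k^{-n}(e)$ cross $k$ at angles tending to zero as $n\to\infty$, uniformly in $e$.

The curves defining $\Lambda$ fill $\partial U$, so $\Lambda$ contains a pseudo-Anosov element $\varphi$ [F]. Choose $j$ such that $\varphi^j(c)$ crosses $k$. As $k$ separates, there are crossings in both directions. For large $n$, every $t_k^{-n}(e)$ follows $k$ closely for a full turn. So $\lambda=t_k^n\varphi^j$ satisfies (1).

For (2), conjugate $\varphi$ by a high power of $t_k$, so that its attracting lamination $\mu^+$ crosses $k$ at a smaller angle than any disk does. By Klarreich's theorem [K], if curves converge to an ending lamination in the Gromov boundary of the curve graph, then every Hausdorff limit of their geodesics contains it. Hence $\mu^+$ is not a limit of disks, nor of curves within distance $5$ of disks. For any sequence $x_n$ of the latter curves, $\varphi^{-n}(x_n)$ therefore converges to the repelling lamination $\mu^-$.

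Every leaf of a lamination containing $\mu^-$ accumulates on $\mu^-$, and so crosses $c$. Thus the geodesics $\varphi^{-n}(x_n)$ cannot all contain a segment of length $n$ that does not cross $c$. So (2) holds for some $\lambda=\varphi^n$, with the metric transported by $\lambda$. ∎

We fix the following notation for the rest of the paper. Write $(V,W)=(V_1,W_1)\#(V_2,W_2)$, where the first summand is the genus two splitting of $S^3$, with standard primitive disks $c,c'\subset V_1$. Choose a non-separating disk $b\subset W_2$ as follows.

- If $g=3$, let $b$ be the meridian of $W_2$. It is semiprimitive.
- If $g\ge4$, choose $b$ so that every disk of $V_2$ crosses it in both directions. This is possible by Lemma 5.1(1), applied to $V_2$ and two disks of $W_2$, since the twists then extend over $W_2$.

In the second case, every disk of $V$ which meets $b$ crosses it in both directions, as one sees by surgery along the disk between $V_1$ and $V_2$. In neither case is $b$ primitive.

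Put $S=\partial W_b$, and shrink the scars of $b$ to points $B_1,B_2$. An essential curve in $S$ is *near* if it is within distance $5$ of a disk of $W_b$. Apply Lemma 5.1(2) to $W_b,c,c'$. The twisting curves can be drawn in $\Sigma-b$ so that they bound disks in $V$. Thus $\lambda$ is induced by a homeomorphism of $V$ fixing $\partial b$. Put
$$a=\lambda(c),\qquad a'=\lambda(c').$$
These are disks in $V$ missing $b$, and $a$ is not near.

A *system* is a set of disjoint, non-isotopic disks in $V$ missing $b$, whose classes span a subgroup of rank at least two in $H_1(\Sigma)$. Let $\mathcal S$ be the poset of systems. We identify posets with their order complexes.

Let $\sigma$ be any set of disjoint disks in $V$, and take all curves to be geodesics on $\Sigma$. A *wave* of $\sigma$ on a disk $x$ missing $b$ is a subarc of $\partial\sigma-b$ which ends at two crossings with $x$, and whose lift to the universal cover $\widetilde V$ has both ends on one lift of $x$. Let $\mathcal S(\sigma)$ consist of the systems on whose members $\sigma$ has no wave. This does not depend on the metric, and $\mathcal S(\sigma)\subset\mathcal S(\sigma')$ if $\sigma'\subset\sigma$.

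**Lemma 5.2.** *The posets $\mathcal S$ and $\mathcal S(\sigma)$ are contractible.*

*Proof.* Consider the systems whose members lie in a finite set $\mathcal X$. Let $\alpha$ be a shortest wave of $\sigma$ on any member of $\mathcal X$, say on $x$. Lifts of disks separate $\widetilde V$. So if the interior of $\alpha$ met $x$, or a disk $y\in\mathcal X$ disjoint from $x$, then $\alpha$ would contain a shorter wave.

Surgery on $\partial x$ along $\alpha$ therefore gives essential simple curves, which bound disks $x',x''$ by Dehn's lemma. These miss $b$, $x$ and every such $y$. Each meets $\sigma$ fewer times than $x$ does, and $[x]=\pm[x']\pm[x'']$.

For systems $X$ containing $x$, use the inclusions
$$X\subset X\cup\{x',x''\}\supset(X-\{x\})\cup\{x',x''\},$$
and leave the other systems fixed. This defines a homotopy which is stationary on $\mathcal S(\sigma)$. Replacing $x$ by $x',x''$ decreases $\sum_{y\in\mathcal X}3^{|\partial y\cap\partial\sigma|}$, where only crossings are counted. By induction, $\mathcal S(\sigma)\to\mathcal S$ is a homotopy equivalence.

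If $\sigma$ is itself a system, an outermost arc argument shows that $\mathcal S(\sigma)$ consists of the systems disjoint from $\sigma$. It is then contracted by $X\subset X\cup\sigma\supset\sigma$. ∎

The *strands* of $\sigma$ are the components of $\partial\sigma-b$. We regard them as closed curves in $S$ or as arcs with ends in $\{B_1,B_2\}$. The next lemma adapts the outermost disk arguments of [Li, MS].

**Lemma 5.3.** *Let $\sigma$ be a simplex of $\mathcal P(V)$ and let $X\in\mathcal S(\sigma)$. Then at least one of the following holds.*

1. *Every member of $X$ which is essential in $S$ is near.*
2. *$g=3$, and the strands of $\sigma$ missing $X$ form a non-empty family of parallel arcs from $B_1$ to $B_2$.*

*Proof.* Take $D\in\sigma$. If $D$ meets $X$, the boundary arc of an outermost subdisk of $D$ is not a wave, so it crosses $b$. Surgery gives a disk having exactly these crossings with $b$. So there are at least two of them, and they occur in both directions if $g\ge4$. Hence, whether or not $D$ meets $X$, some strand of $D$ misses $X$. If $g\ge4$ we can take it to be closed or to have both ends at one $B_j$.

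Strands of these two kinds are essential curves in $S$, by Lemma 2.1 and because $D$ is non-separating and not parallel to $b$. Two non-parallel strands from $B_1$ to $B_2$ also form an essential curve. So if (2) fails, the strands missing $X$ contain an essential simple closed curve $y$.

The strands of $D$ alone also contain such a curve $y_D$. Otherwise $\partial D$ and $\partial b$ would lie in a one-holed torus. They would cross at least twice, making $\partial D$ a proper power in $\pi_1(W)$, although $D$ is primitive.

Let $E$ be dual to $D$. Since $E\ne b$, Lemma 2.1 gives a strand $e$ of $E$ bounding a disk of $W_b$. Each of the pairs $(y,y_D)$ and $(y_D,e)$ has intersection number at most two, and hence distance at most two. As $X$ misses $y$, (1) follows. ∎

We need two more tools.

*Eyeglass twists* [FS]. Let $v\subset\Sigma$ be an arc from $\partial b$ to $\partial a$, otherwise missing both, and let $k$ be their band sum along $v$. The map
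$$T_v=t_at_bt_k^{-1}$$
extends over $V$, where $a$ bounds a disk and $b,k$ cobound an annulus. It extends over $W$ for the symmetric reason. If $v$ starts at $B_j$, then $T_v$ acts on $(S,B_1,B_2)$ by pushing $B_j$ along $v$, around $\partial a$, and back.

*Positions.* Let $B$ be a point on a closed hyperbolic surface, with a fixed lift $\widetilde B$. For an essential curve $x$ missing $B$, isotope $x$ to its geodesic, dragging $\widetilde B$ along. The closed complementary region of the lifted geodesics in which $\widetilde B$ lands is $\operatorname{pos}(x)$. Disjoint curves have intersecting positions, and point-pushing acts on positions by deck transformations.

More generally, consider the multicurves on the marked surface which become a given multicurve $\Delta$ when $B$ is forgotten. By [KLS, Theorem 7.1], position identifies them with the vertices and edges of the tree dual to the lifts of $\Delta$. An edge occurs when $B$ lies between two parallel curves.

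## 6. The primitive disk complexes

**Theorem 6.1.** *If $g=3$, then $\mathcal G$ and $\mathcal P(V)$ are connected.*

*Proof.* It suffices to show that any two primitive disks $a^0,a^1\subset V$ are equivalent. Choose neighbors $b^0,b^1$ of them. Write $L=V_0\cup(\Sigma\times[-1,1])\cup W_0$, with $V_0,W_0$ smaller copies of $V,W$. Extend $a^i\subset V_0$ by $\partial a^i\times[-1,\frac12]$, and extend $b^i\subset W_0$ by $\partial b^i\times[-\frac12,1]$. For each $i$ the two extended disks are disjoint.

Say that a diffeomorphism of $L$ *flattens* a disk if it carries a slightly larger disk into a level torus. If it flattens some of finitely many disjoint disks, it can be isotoped, keeping those fixed, to flatten all of them.

Join $a^0$ to $a^1$ by a sequence of disks in $V_0$ with consecutive terms disjoint, and similarly join $b^0$ to $b^1$ in $W_0$. Flattening the terms successively gives an isotopy $\varphi_\theta$, $0\le\theta\le1$, which always flattens a disk in $V_0$ and a disk in $W_0$. By shrinking collars at the two ends, we arrange that $\varphi_i$ flattens the extended disks $a^i,b^i$ for $i=0,1$.

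Put $e_{(s,\theta)}=\varphi_\theta|_{\Sigma\times\{s\}}$. The part $s\le0$ of the boundary of the square lies in $O_V$, and the part $s\ge0$ lies in $O_W$. Both $a^i$ and $b^i$ are visible at $(0,i)$. These conditions persist when we make the family generic.

The bad points form a closed discrete set, so there are finitely many. Enlarge both $O_V$ and $O_W$ by disjoint small disks about them, obtaining an open cover $O_V',O_W'$ of the square. By Lemma 4.4, $\Phi$ extends to a locally constant function on $O_V'\cap O_W'$.

The points $(0,0)$ and $(0,1)$ are joined by a path in $O_V'$ and by a path in $O_W'$. Since the square has trivial first homology, the Mayer–Vietoris sequence shows that they lie in one component of $O_V'\cap O_W'$. Hence $\Phi(a^0)=\Phi(a^1)$. ∎

**Corollary 6.2.** *The genus three Goeritz group of every lens space is finitely generated.*

*Proof.* The group acts on the connected graph $\mathcal G$. It suffices to show that there are finitely many orbits of edges and that vertex stabilizers are finitely generated.

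A dual pair exhibits the splitting as a stabilization of a genus two splitting. For disjoint primitive disks $D\subset V$ and $E\subset W$, Lemma 2.2 gives a dual $D^*$ of $D$ missing $E$, and a dual $E^*$ of $E$ missing $D$. Banding $E^*$ with copies of $D$ along $\partial D^*$ makes it disjoint from $D^*$. The two dual pairs then exhibit a double stabilization of a genus one splitting. In both cases [BO] gives finitely many orbits.

Compressing along a primitive disk gives a genus two splitting with a trivial arc in one handlebody. The stabilizer of the disk thus maps onto the genus two Goeritz group, which is finitely generated [CK2]. The kernel is a quotient of the fundamental group of the space of trivial arcs in that handlebody, which is finitely generated [S]. ∎

**Theorem 6.3.** *If $g=3$, then $H_1(\mathcal P(V);\mathbb Z)$ has infinite rank.*

*Proof.* We use the notation of Section 5 and the pair $(H,\tau)$ of Section 3, so that $S=\partial H$ and $\partial\tau=\{B_1,B_2\}$. Choose disjoint arcs $v_1,v_2$ in $S-(a\cup a')$ from $B_1,B_2$ to opposite sides of $a$. The eyeglass twists $T_j=t_at_bt_{k_j}^{-1}$ along these arcs commute and fix the system $\{a,a'\}$. Let $\Gamma=\mathbb Z^2$ act through them.

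For a $\Gamma$-space $Y$, let $H^*_\Gamma(Y)$ be the cohomology of its Borel construction with coefficients in $\mathbb Z\Gamma$. Let $\omega$ generate $H^2(\Gamma;\mathbb Z\Gamma)\cong\mathbb Z$. We say that $Y$ *kills* $\omega$ if $\omega$ maps to zero in $H^2_\Gamma(Y)$. This property pulls back along equivariant maps. It is unchanged by an equivariant map that is a homotopy equivalence.

For connected $Y$ there is an exact sequence
$$\operatorname{Hom}_\Gamma(H_1(Y),\mathbb Z\Gamma)\to H^2(\Gamma;\mathbb Z\Gamma)\to H^2_\Gamma(Y).$$
Every nonzero ideal of $\mathbb Z\Gamma$ has infinite rank. By Theorem 6.1, it therefore suffices to show that $\mathcal P(V)$ kills $\omega$.

The members of a system that are non-separating in $H$ represent two or three isotopy classes there, and they cut $H$ into balls. Let $\mathcal S_0$ consist of the systems for which these classes are exactly $a,a'$. For a triple $\Delta=\{a,a',m\}$, define $\mathcal S_\Delta$ likewise. Put
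$$\mathcal S'=\mathcal S-\mathcal S_0,\qquad \mathcal N'=\bigsqcup_\Delta\mathcal S_\Delta,\qquad \mathcal N=\mathcal S_0\cup\mathcal N'.$$
These posets are $\Gamma$-invariant. The complexes $\mathcal S'$ and $\mathcal N$ cover $\mathcal S$ and intersect in $\mathcal N'$.

**Claim 1.** *Each $\mathcal S_\Delta$ kills $\omega$.*

Let $\mathbf T$ and $\mathbf T_H$ be the trees dual to the lifts of $\Delta$ in the universal covers of $S$ and $H$, with natural map $\pi\colon\mathbf T\to\mathbf T_H$. Choose $\widetilde B_1,\widetilde B_2$ in one lift of $S-(a\cup a')$. They project to the ends of one lift of $\tau$, inside a lift of the ball $H-(a\cup a')$.

Positions with respect to the two points give maps $p_1,p_2\colon\mathcal S_\Delta\to\mathbf T$. Since systems miss $\tau$, we have $\pi p_1=\pi p_2$.

The twist $T_j$ leaves $p_{3-j}$ unchanged. It changes $p_j$ by a generator $\gamma_j$ of the stabilizer of the closed edge $\varepsilon_j$ dual to the lift of $a$ at the end of the lifted arc $v_j$. The edges $\pi(\varepsilon_1),\pi(\varepsilon_2)$ correspond to the two copies of $a$ on the lifted ball. The lift of $m$ in that ball separates them, so these closed edges are disjoint. Hence the invariant open sets $U_j=p_j^{-1}(\mathbf T-\varepsilon_j)$ cover $\mathcal S_\Delta$.

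No nontrivial power of $\gamma_j$ fixes another edge, so $\langle\gamma_j\rangle$ acts freely on the components of $\mathbf T-\varepsilon_j$. This gives a locally constant map $U_j\to\mathbb Z$, equivariant for the $j$-th projection $\Gamma\to\mathbb Z$. Let $\xi_j$ be the pullback by that projection of a generator of $H^1(\mathbb Z;\mathbb Z[\mathbb Z])$. Then $\xi_j$ vanishes on the Borel construction of $U_j$. Therefore $\omega=\pm\,\xi_1\smile\xi_2$ vanishes on that of $U_1\cup U_2$.

**Claim 2.** *$\mathcal S'$ kills $\omega$.*

By Claim 1, the classes $\omega$ on $\mathcal S'$ and $0$ on $\mathcal N$ agree on $\mathcal N'$. By Mayer–Vietoris they are restrictions of one class in $H^2_\Gamma(\mathcal S)$. This group equals $H^2(\Gamma;\mathbb Z\Gamma)$ by Lemma 5.2. The class vanishes at the fixed point $\{a,a'\}\in\mathcal N$, so it is zero.

**Claim 3.** *$\mathcal P(V)$ kills $\omega$.*

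Let $\mathcal A$ be the set of isotopy classes of arcs in $S$ from $B_1$ to $B_2$ which miss some system. We first check that $\Gamma$ acts freely on $\mathcal A$. An arc $\alpha\in\mathcal A$ is homotopic to $\tau$ in $H$, so its algebraic intersection with $a$ is zero. If a nontrivial element $t_a^{n_1+n_2}t_{k_1}^{-n_1}t_{k_2}^{-n_2}$ fixed $\alpha$, then $\alpha$ would miss at least two of $k_1,a,k_2$. These are parallel curves in $S$, with $B_j$ between $k_j$ and $a$. So $\alpha$ would stay between $k_1$ and $k_2$ and cross $a$ algebraically once, a contradiction.

Let $\mathcal N'_\alpha\subset\mathcal N'$ consist of the systems missing $\alpha$. The only possible member of such a system that is inessential in $S$ is $\partial N(\alpha)$, and deleting it is a deformation retraction. After we shrink $\alpha$ to a point, position embeds the retract in a disjoint union of subdivided trees. So $\mathcal N'_\alpha$ is homotopy equivalent to a forest.

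Form $\mathcal Y$ by attaching to $\mathcal S'$ a cone on $\mathcal N'_\alpha$ for each $\alpha\in\mathcal A$. By freeness,
$$H^2_\Gamma(\mathcal Y,\mathcal S')\cong\prod_{\alpha\in\mathcal A/\Gamma}H^1(\mathcal N'_\alpha;\mathbb Z\Gamma)=0 .$$
Hence $\mathcal Y$ kills $\omega$ by Claim 2.

Let $\mathcal Z$ be the poset of pairs $(\sigma,X)$, where $\sigma$ is a simplex of $\mathcal P(V)$ and $X\in\mathcal S(\sigma)$. Set $(\sigma,X)\le(\sigma',X')$ if $\sigma\supset\sigma'$ and $X\subset X'$. The pairs whose first entry contains $\sigma$ deformation retract onto $\{\sigma\}\times\mathcal S(\sigma)$, which is contractible. By Quillen's fiber lemma, the equivariant projection $\mathcal Z\to\mathcal P(V)$ is a homotopy equivalence.

If $(\sigma,X)\in\mathcal Z$ and $X\in\mathcal N$, then Lemma 5.3(2) holds, because $a$ is not near. It determines an arc $\alpha(\sigma,X)\in\mathcal A$ missing $X$. Comparable pairs of this kind determine the same arc, since a strand of $\sigma'$ missing $X'$ is also a strand of $\sigma$ missing $X$.

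Send $(\sigma,X)$ to $X$ if $X\in\mathcal S'$, and to the cone point of $\alpha(\sigma,X)$ if $X\in\mathcal S_0$. This defines an equivariant simplicial map $\mathcal Z\to\mathcal Y$. Hence $\mathcal Z$ and $\mathcal P(V)$ kill $\omega$. ∎

**Theorem 6.4.** *If $g\ge4$, then $\mathcal P(V)$ has infinitely many components.*

*Proof.* We forget $B_2$ and put $B=B_1$. Let $P$ be $\partial V_2$ cut along $b$, with the boundary at $B_2$ capped off. It is a one-holed surface of positive genus. Put $C=V_1\natural(P\times I)$, so that $S-B$ lies in $\partial C$.

Since $\partial V_2-b$ is incompressible in $V_2$, the group $\pi_1(V_1)*\pi_1(\partial V_2-b)$ injects into $\pi_1(V)$. So the boundary of any disk of $V$ missing $b$ bounds a disk in $C$. It is essential in $S$, because $\partial P$ is nontrivial in $\pi_1(C)$ and $\partial b$ is nontrivial in $\pi_1(V)$.

Let $F$ be $S$ compressed along $a$, a closed surface of genus $g-2\ge2$. The map $\lambda$ extends over $C$. Hence $C$ cut along $a$ is $P\times I$ with one $1$-handle, whose cocore is $a'$. By Lemma 2.1, an essential curve $y\subset F-B$ bounding a disk in this manifold can be isotoped off $a'$. It is therefore $a'$ or the boundary of a one-holed torus in $F-B$ containing $a'$. For a fixed hyperbolic metric on $F$, this gives
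$$\operatorname{pos}_F(y)\subset Z_0:=\operatorname{pos}_F(a')\subset\widetilde F.\tag{6.1}$$

Give $S$ the metric of Lemma 5.1(2), with $a$ geodesic, and let $\Omega=\operatorname{pos}(a)\subset\widetilde S$. This is the universal cover of $S$ cut along $a$. The inclusion of that surface in $F$ lifts to a map $\iota\colon\Omega\to\widetilde F$ respecting the lifts of $B$. It wraps each boundary line of $\Omega$ around a lifted scar of $a$.

**Claim.** *There is a constant $K$ such that, for every near disk $x\subset V$ missing $b$, the set $\iota(\operatorname{pos}(x)\cap\Omega)$ lies within $K$ of $Z_0$.*

It suffices to treat a point $z$ interior to both $\operatorname{pos}(x)$ and $\Omega$. Let $\psi$ be the end of an isotopy of $S$, fixed near $a$, that drags $B$ along the projection of a path in $\Omega$ from $\widetilde B$ to $z$. If $x^*$ is the geodesic of $x$, then $\psi^{-1}(x^*)$ has the same position as $x$. So we may take $x=\psi^{-1}(x^*)$ in $S-B$.

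The curve $x$ crosses $a$. An outermost subdisk of its disk in $C$ gives a curve $y\subset F-B$, essential by Lemma 2.1, to which (6.1) applies. The curve $\psi(y)$ consists of an arc of $x^*-a$ and an arc in a scar. Its length is therefore uniformly bounded, by Lemma 5.1(2). Hence each lift of $\psi(y)$ lies within a uniform distance $K$ of the corresponding geodesic in $\widetilde F$.

The point $\iota(z)$ lies on the same side of each such lift as $\operatorname{pos}_F(y)$ does of its geodesic. So $\iota(z)$ is within $K$ of $\operatorname{pos}_F(y)$, which proves the claim.

Let $r\colon\widetilde S\to\Omega$ be the nearest point retraction. Choose a closed metric neighborhood $Z$ of $Z_0$ large enough to contain the $K$-neighborhood of $Z_0$ and every lifted scar meeting that neighborhood. If $\operatorname{pos}(c)$ misses $\Omega$, require also that $Z$ contain the image of the boundary line separating the two.

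Let $c=x_0,\dots,x_n$ be near disks of $V$ missing $b$, with consecutive terms disjoint. Then the connected set
$$r\bigl(\operatorname{pos}(x_0)\cup\dots\cup\operatorname{pos}(x_n)\bigr)\quad\text{lies in }\iota^{-1}(Z).\tag{6.2}$$
Indeed, if $\operatorname{pos}(x_i)$ meets $\Omega$, it retracts into $\operatorname{pos}(x_i)\cap\Omega$ and the boundary lines meeting this set, so the claim applies. Otherwise it retracts into one boundary line. For $i>0$, the region $\operatorname{pos}(x_{i-1})$ meets that line or lies beyond it. By induction the whole line maps into $Z$.

The set $Z$ is convex, and its complement contains arbitrarily large balls. Choose a lifted scar outside $Z$. Choose an embedded arc $v$ from $B$ to $a$ whose lift to $\widetilde F$ ends on this scar. Such an arc exists because self-intersections of a path can be pushed off its end.

The visual angle about the center of the scar lifts to a continuous function $\vartheta\colon\Omega\to\mathbb R$. By convexity, $\vartheta$ varies by at most $\pi$ on any connected subset of $\iota^{-1}(Z)$. On the other hand, $T_v$ acts on positions by a deck transformation which preserves $\Omega$, commutes with $r$, and changes $\vartheta$ by $\pm2\pi$.

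Suppose that $c$ and $T_v^n(c)$ are joined in $\mathcal P(V)$ by a path with vertices $D_i$. By Lemma 5.2, each $\mathcal S(D_i)$ is connected and meets $\mathcal S(D_{i+1})$. So their union contains a path from $\{c,c'\}$ to $T_v^n\{c,c'\}$. By Lemma 5.3, this gives a sequence of near disks from $c$ to $T_v^n(c)$ with consecutive terms disjoint.

Now (6.2) yields $2\pi|n|\le\pi$, so $n=0$. The primitive disks $T_v^n(c)$ therefore lie in distinct components. ∎

Together with the genus two theorem of Cho and Koda [CK1], these results give the classification in all genera.

**Theorem 6.5.** *Let $(V,W;\Sigma)$ be a Heegaard splitting of genus $g\ge2$ of $L(p,q)$, where $1\le q\le p/2$.*

1. *If $g=2$ and $p\equiv\pm1\pmod q$, then $\mathcal P(V)$ is contractible.*
2. *If $g=3$, then $\mathcal P(V)$ is connected and its first homology has infinite rank.*
3. *In all other cases, $\mathcal P(V)$ has infinitely many components.*
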